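# Bounded entropy solutions of systems with coinciding shocks and rarefactions: uniqueness, and its failure for large nonconvex data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bianchini constructed a continuous semigroup of $L^\infty$ solutions for systems with Riemann coordinates and coinciding shocks and rarefactions, assuming that each field is genuinely nonlinear or linearly degenerate. We prove uniqueness in the class of all bounded entropy solutions, with stability estimates that are uniform in time. We also allow arbitrary nonconvex fields, provided their Riemann coordinates have small oscillation. This proviso cannot be removed: we construct a smooth Temple system and a bounded datum with two solutions that satisfy every convex entropy inequality.

## 1. Setting and results

Consider
$$u_t+f(u)_x=0,\qquad u(0,\cdot)=u_0,\qquad u\in\mathbb R^n .\tag{1}$$
Let $W=\prod W_i$ be a compact box of Riemann coordinates, and let $w\mapsto u(w)$ be a smooth diffeomorphism onto its image. We identify $u$ with $w$ and write $\partial_i=\partial/\partial w_i$. We assume that $f$ is smooth and that the following hold.

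* **(A1)** $\partial_if=\lambda_i\partial_iu$, and the intervals $I_i=\lambda_i(W)$ are disjoint, with $I_1<\dots<I_n$.
* **(A2)** Each field is *straight* (its coordinate curves are line segments in $u$-space) or linearly degenerate ($\partial_i\lambda_i\equiv0$).

Let $\mathsf S$ be the set of straight fields and $\mathsf L$ the set of the remaining ones. *Temple systems* are those with $\mathsf L=\emptyset$.

Solutions take values in a box $E=\prod[a_i,b_i]\subset W$ with $a_i<b_i$. Call field $i$ *monotone on $E$* if $\partial_i\lambda_i\ge0$ on $E$ or $\partial_i\lambda_i\le0$ on $E$. Put
$$\delta(E)=\max\{b_i-a_i:\ i\text{ is not monotone on }E\},\qquad \max\emptyset=0 .$$

An *entropy pair* is a smooth pair $e=(\eta,q)$ on $W$ with $\partial_iq=\lambda_i\partial_i\eta$ for all $i$. It is *admissible* if $\eta$ is convex along every $i$-line with $i\in\mathsf S$. Let $\mathcal E$ be the space of pairs with $\eta$ affine along all these lines. It contains the components of $(u,f)$.

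**Definition.** A measurable $u:(0,\infty)\times\mathbb R\to E$ is an *entropy solution* of (1) if

* for each $(\eta,q)\in\mathcal E$, the equation $\eta(u)_t+q(u)_x=0$ holds weakly with initial datum $\eta(u_0)$;
* for each admissible pair, $\eta(u)_t+q(u)_x\le0$ in distributions on $t>0$.

For Temple systems this is the usual notion of a weak solution satisfying all convex entropy inequalities. Indeed, $\mathcal E$ is then spanned by $(u,f)$ and constants (Lemma 2), and the Hessian of an entropy is diagonal in the eigenbasis. If $\mathsf L\neq\emptyset$, the definition also includes entropy equalities for the curved contact fields, as is customary for linearly degenerate rich systems [14].

### Previous results

For data of large bounded variation, existence and Lipschitz semigroups are due to Serre [15], Baiti–Bressan [2] and, for nonconvex Temple systems, Bianchini [3].

For $L^\infty$ data and genuinely nonlinear Temple systems, Bressan–Goatin [5] constructed a Lipschitz semigroup and characterized its trajectories by an Oleinik-type inequality. See also Heibig [11] and Haspot–Jana [10].

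The most general $L^\infty$ theorem I know for this class is Bianchini's [4, Theorem 1.1]. It assumes that each field is either linearly degenerate, or genuinely nonlinear and straight. It gives a unique *semigroup* $\mathcal S$ on $L^\infty(\mathbb R;E)$ such that:

1. $(t,u_0)\mapsto\mathcal S_tu_0$ is continuous in $L^1_{\rm loc}$;
2. the trajectories are weak entropy solutions;
3. for step data and short times, $\mathcal S_tu_0$ is obtained by piecing together Riemann solutions.

That theorem does not exclude other entropy solutions, and it does not cover fields that lose genuine nonlinearity.

Uniqueness results also exist for special models, such as chromatography [1] and the generalized Aw–Rascle–Zhang system [17]. For genuinely nonlinear $2\times2$ systems there are results under extra decay or regularity hypotheses [6, 8].

On the negative side, Bressan–Shen [7] showed that characteristics can be ill-posed for general systems with $L^\infty$ data. Krupa [12] used convex integration to obtain non-uniqueness for a $p$-system under a *single* entropy inequality.

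### New results

**Theorem A (any box).** Assume (A1) and (A2). Every $u_0\in L^\infty(\mathbb R;E)$ has an entropy solution, and every entropy solution belongs to $C([0,\infty);L^1_{\rm loc})$. If $u^m$ are entropy solutions with $u_0^m\to u_0$ in $L^1_{\rm loc}$, then a subsequence converges in $C([0,T];L^1_{\rm loc})$, for every $T$, to an entropy solution with datum $u_0$.

Write $\|g\|_*=\sup_{x<y}|\int_x^yg|$.

**Theorem B (uniqueness and stability).** Assume (A1) and (A2). There are $\delta_0,C>0$, depending only on the system on $W$, such that the following holds whenever $\delta(E)\le\delta_0$.

(a) Each $u_0\in L^\infty(\mathbb R;E)$ has exactly one entropy solution. These solutions form a semigroup with properties 1–3.

(b) Any two entropy solutions satisfy, for all $t\ge0$,
$$\|u(t)-v(t)\|_*\le C\|u_0-v_0\|_{L^1},\qquad \|u(t)-v(t)\|_{L^2}^2\le C(1+\mathrm{TV}\,v_0)\,\|u_0-v_0\|_{L^1}.$$

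(c) For Temple systems, $\|u(t)-v(t)\|_*\le C\|u_0-v_0\|_*$.

Under the hypotheses of [4] we have $\delta(E)=0$. So Theorem B contains that result, for boxes of any size, and strengthens it to uniqueness of each individual solution. It also covers large data for degenerate convex fields, and every Temple system for data of small oscillation. No trace, decay or variation assumption is made on the solutions.

**Theorem C (the restriction on $\delta(E)$ is needed).** There is a smooth $4\times4$ Temple system satisfying (A1), with three linearly degenerate fields and a strictly convex entropy, for which some $u_0\in L^\infty(\mathbb R;W)$ has two entropy solutions. Both are limits of BV entropy solutions. No semigroup on $L^\infty(\mathbb R;W)$ has properties 1–3.

The proofs work with potentials of conserved quantities. The entropies $|\rho_i^k|$ used below are classical for Temple systems [16]. The comparison argument is inspired by Crandall and Lions' doubling of variables and by the test functions of Lions–Souganidis [13]. Proposition 8 extends the Hopf–Lax formula.

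Unless stated otherwise, $c,C>0$ depend only on the system on $W$.

## 2. The space $\mathcal E$

Entropies are the solutions of
$$\partial_i\partial_j\eta=\Gamma_{ij}\partial_i\eta+\Gamma_{ji}\partial_j\eta\quad(i\ne j),\qquad \Gamma_{ij}=\frac{\partial_j\lambda_i}{\lambda_j-\lambda_i}.\tag{2}$$
We use the classical solution of the Goursat problem for conservative systems with Riemann coordinates (Darboux, Tsarev; see [16, Ch. 12]):

> Given $w^*\in W$ and smooth functions on the $n$ coordinate axes through $w^*$ that agree at $w^*$, exactly one smooth entropy on $W$ has these traces.

The uniqueness is that of a linear Volterra system, and it also holds on each coordinate slice through $w^*$.

Give $\mathcal E$ the $C^1(W)$ norm, and let $e_t=(0,-1)$ and $e_x=(1,0)$.

**Lemma 1.** For each $i$ and $k\in W_i$ there is $N_i^k=(\rho_i^k,\sigma_i^k\rho_i^k)\in\mathcal E$ such that $\sigma_i^k(w)\in I_i$ and $\rho_i^k(w)/(w_i-k)>0$, and both of these functions are smooth in $(k,w)$.

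For $j\in\mathsf L$ there is a smooth $m_j>0$ such that $M_j[g]:=g(w_j)(m_j,\lambda_jm_j)\in\mathcal E$ for all smooth $g$.

*Proof.* Let $i\in\mathsf S$, so that $\partial_i^2u=\gamma_i\partial_iu$. An entropy $\eta$ is affine on an $i$-line exactly when $L_i\eta:=\partial_i^2\eta-\gamma_i\partial_i\eta$ vanishes there. For $j\neq i$, differentiating (2) gives
$$\partial_jL_i\eta=\Gamma_{ij}L_i\eta+\alpha\,\partial_i\eta+\beta\,\partial_j\eta ,$$
with $\alpha,\beta$ independent of $\eta$. Taking for $\eta$ the components of $u$ shows $\alpha=\beta=0$. Hence an entropy that is affine on one $i$-line is affine on all of them.

Now let $i$ be arbitrary. Fix $w^0\in W$, and let $s(w_i)$ be increasing arclength in $u$-space on the $i$-axis through $w^0$. Solve the Goursat problem at the point of this axis where $w_i=k$, with trace $s(w_i)-s(k)$ on this axis and zero on the others. The solution $\eta$ vanishes on $\{w_i=k\}$, and we normalize $q$ to vanish there too. By the first paragraph, $(\eta,q)\in\mathcal E$.

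Integrating $\partial_iq=\lambda_i\partial_i\eta$ gives $q=\sigma\eta$. For $i\in\mathsf S$, $\sigma$ is the arclength mean of $\lambda_i$ on the $i$-segment joining $w$ to $\{w_i=k\}$. For $i\in\mathsf L$, $\sigma=\lambda_i$. In both cases $\sigma\in I_i$ is smooth in $(k,w)$. The other entropy equations read
$$\partial_j\eta=\frac{\partial_j\sigma}{\lambda_j-\sigma}\,\eta\qquad(j\ne i).$$
Integrating them from the axis gives $\eta=(s(w_i)-s(k))\,m$, with $m>0$ smooth in $(k,w)$. This defines $N_i^k$.

If $i\in\mathsf L$, then $m$ is independent of $k$, solves the displayed equations, and is affine along the straight fields. Since $\partial_i\lambda_i=0$, the last assertion follows. ∎

**Lemma 2.** For each $w^*\in W$, every $e\in\mathcal E$ has a unique representation
$$e=\alpha e_t+\beta e_x+\sum_{i\in\mathsf S}c_iN_i^{w_i^*}+\sum_{j\in\mathsf L}M_j[g_j],\qquad g_j(w_j^*)=0 .$$
The coefficients and the norms $\|g_j\|_{C^1}$ are bounded by $C\|e\|$.

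*Proof.* The value $e(w^*)$ determines $\alpha$ and $\beta$. The term with index $i$ vanishes on all axes through $w^*$ except the $i$-th. On that axis it matches the trace of $\eta-\eta(w^*)$ for exactly one choice of $c_i$ or $g_i$. Uniqueness for the Goursat problem completes the proof. ∎

### A determinant

Let $r=|\mathsf S|+2$, and let $e^0_1,\dots,e^0_r$ be the pairs $e_t,e_x,N_i^{w_i^0}$ $(i\in\mathsf S)$. On $\mathbb R^r\times\prod_{j\in\mathsf L}C^\infty(W_j)$, with $C^1$ norms, define
$$\pi(c,g)=\sum c_le_l^0+\sum M_j[g_j]\in\mathcal E .$$
By Lemma 2, $\pi$ has a bounded linear right inverse $e\mapsto\tilde e$, and $\ker\pi$ has a basis $(\kappa_j)_{j\in\mathsf L}$.

For a product $\nu=\bigotimes_{j\in\mathsf L}\nu_j$ of probability measures on the intervals $W_j$, set
$$\mathrm{ev}_\nu(c,g)=\Big(c,\big(\textstyle\int g_j\,d\nu_j\big)_{j\in\mathsf L}\Big)\in\mathbb R^{n+2},$$
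$$D_\nu(e_1,\dots,e_r)=\det\big(\mathrm{ev}_\nu\tilde e_1,\dots,\mathrm{ev}_\nu\tilde e_r,(\mathrm{ev}_\nu\kappa_j)_{j\in\mathsf L}\big).$$
For Temple systems this is simply a determinant on the $(n+2)$-dimensional space $\mathcal E$.

We use the subscript $\omega$ when $\nu$ is the Dirac mass at $\omega$. Each $\nu_j$ enters only one row of the matrix, so
$$D_\nu=\int D_\omega\,d\nu(\omega).\tag{3}$$

We claim that, for all $\nu$ and all $k_i\in W_i$,
$$D_\nu\big(e_t,e_x,(N_i^{k_i})_{i\in\mathsf S}\big)\ \text{ has a fixed sign and modulus at least }c.\tag{4}$$
Take first a Dirac mass at $\omega$. A relation among the columns means $\tilde e+\kappa=(0,g)$, where $g_j(\omega_j)=0$, $\kappa\in\ker\pi$, and $e$ is a combination of $e_t,e_x,N_i^{k_i}$. Apply $\pi$ and use Lemma 2 at the point $(k,\omega)$. The coefficients of $e$ vanish and $g=0$, so $\kappa=0$. Thus the determinant never vanishes for Dirac masses. Connectedness, compactness and (3) give (4).

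Call $\zeta\in\mathcal E^*$ *$(\nu,\varepsilon)$-balanced* if
$$\Big|\zeta(M_j[g])-\zeta(M_j[1])\int g\,d\nu_j\Big|\le\varepsilon\|g\|_{C^1}\qquad\text{for all }j\in\mathsf L\text{ and all }g .$$
In that case $\hat\zeta=\big((\zeta(e_l^0))_l,(\zeta(M_j[1]))_j\big)\in\mathbb R^{n+2}$ satisfies
$$|\zeta(\pi\phi)-\hat\zeta\cdot\mathrm{ev}_\nu\phi|\le C\varepsilon\|\phi\|\qquad\text{for all }\phi.\tag{5}$$

**Lemma 3.** Let $\zeta$ be $(\nu,\varepsilon)$-balanced, with $\zeta(e_t)=\zeta(e_x)=0$. Suppose that for each $i\in\mathsf S$ there is $k_i$ with $|\zeta(N_i^{k_i})|\le\varepsilon$. Then $\|\zeta\|\le C\varepsilon$.

*Proof.* By (5), $\hat\zeta$ is $O(\varepsilon)$ on each column of the matrix in (4). That matrix has a bounded inverse, so $|\hat\zeta|\le C\varepsilon$. Now apply (5) with $\phi=\tilde e$. ∎

### Monotone fields

Fix $i\in\mathsf S$ with $\partial_i\lambda_i\ge0$ on $E$. Write $N(k)=N_i^k$ and $\varsigma_j=\operatorname{sgn}(i-j)$. Let $\mathcal B_i$ be the convex cone of those $\zeta\in\mathcal E^*$ that satisfy

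* $\zeta(e_t)\ge0$;
* $\varsigma_j\zeta(N_j^{a_j})\ge0\ge\varsigma_j\zeta(N_j^{b_j})$ for $j\in\mathsf S\setminus\{i\}$;
* $\varsigma_j\zeta(M_j[g])\ge0$ for $j\in\mathsf L$, whenever $g\ge0$ on $[a_j,b_j]$.

**Lemma 4.** (a) There is $K$ with the following property. If $\zeta\in\mathcal B_i$, $\theta>0$, and $\zeta(N(k))+\theta \exp(Kk)\ge0$ on $[a_i,b_i]$, then equality holds for at most one $k$.

(b) There is $\zeta_*\in\mathcal B_i$ with $\zeta_*(N(k))<0$ for all $k\in[a_i,b_i]$.

*Proof.* (a) For $j\in\mathsf S\setminus\{i\}$ choose $k_j\in[a_j,b_j]$ with $\zeta(N_j^{k_j})=0$. Positive functionals are measures, so $\zeta$ is $(\nu,0)$-balanced for some $\nu_j$ supported in $[a_j,b_j]$.

By (5), $\hat\zeta$ annihilates the $n-1$ vectors $\mathrm{ev}_\nu\tilde N_j^{k_j}$ and $\mathrm{ev}_\nu\kappa_j$. By (4), the images of $e_t,e_x,N(a_i)$ form a basis of $\mathbb R^{n+2}$ modulo these vectors. Let $[e]_\nu\in\mathbb R^3$ be the coordinates of the image of $e$ in this basis. Then
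$$\zeta(e)=[e]_\nu\cdot\big(\zeta(e_t),\zeta(e_x),\zeta(N(a_i))\big),$$
$$\det\big([e_1]_\nu,[e_2]_\nu,[e_3]_\nu\big)=\frac{D_\nu(e_1,e_2,e_3,(N_j^{k_j})_j)}{D_\nu(e_t,e_x,N(a_i),(N_j^{k_j})_j)} .$$
By (3) and (4), this $3\times3$ determinant is a weighted average of the corresponding determinants for Dirac masses.

For a Dirac mass at $\omega$, the pairs that we factored out vanish on the $i$-line $\ell$ whose other coordinates are the $k_j$ and $\omega_j$. So $[e]_\omega$ can be read from the restriction of $e$ to $\ell$. On $\ell$ write $N(a_i)=(s,\varphi(s))$. Here $s=s(w_i)$ is an increasing affine parameter and $\varphi'=\lambda_i$, so $\varphi$ is convex on $\ell\cap E$. Moreover, on $\ell$,
$$N(k)=\mu(k)\big(s-s(k),\ \varphi(s)-\varphi(s(k))\big),\qquad\mu\ge c.\tag{6}$$
Thus $[N(k)]_\omega=\mu(k)\big(\varphi(s(k)),-s(k),1\big)$.

For any curve of the form $[N]=\mu\,(\chi,-s,1)$, with primes denoting derivatives in $k$,
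$$\det([e_t],[e_x],[N])=\mu,\qquad \det([e_t],[N],[N'])=\mu^2s',$$
$$\det([N],[N'],[N''])=\mu^3(s'\chi''-\chi's'').$$
For Dirac masses the first two determinants are at least $c$ and the third is nonnegative. By averaging, the same holds for $\nu$. Hence $[N]_\nu=\mu(\chi,-s,1)$, where $\mu,s'\ge c$, the functions $\mu,s$ are bounded in $C^2$ uniformly in $\zeta$, and $\chi$ is a convex function of $s$.

It follows that $\zeta(N)/\mu=\chi\,\zeta(e_t)-s\,\zeta(e_x)+\zeta(N(a_i))$ is convex in $s$. For $K$ large, independently of $\zeta$, the function $\exp(Kk)/\mu$ is strictly convex in $s$. A nonnegative strictly convex function has at most one zero.

(b) Take an $i$-line $\ell$ through an interior point of $E$, with the notation of (6). Let $w^*\in\ell$ have $w_i^*=a_i$, and let $\sigma\in I_i$ be the slope of the chord of $\varphi$ over $\ell\cap E$. For $\varepsilon>0$ set
$$\zeta_*(\eta,q)=\sigma\eta(w^*)-q(w^*)-\varepsilon\,\frac{d\eta}{ds}\Big|_\ell .$$
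Then $\zeta_*(N(k))=\mu(k)\big(\varphi(s(k))-\sigma s(k)-\varepsilon\big)<0$ and $\zeta_*(e_t)=1$. Also, with all functions evaluated at $w^*$,
$$\zeta_*(N_j^k)=\rho_j^k(\sigma-\sigma_j^k)+O(\varepsilon),\qquad \zeta_*(M_j[g])=g(w_j^*)\big(m_j(\sigma-\lambda_j)+O(\varepsilon)\big).$$
By (A1), $\zeta_*\in\mathcal B_i$ for small $\varepsilon$. ∎

## 3. Potentials and the proof of Theorem A

Let $u$ be an entropy solution. For $e=(\eta,q)\in\mathcal E$, let $P_ue$ be the Lipschitz function on $t\geq0$ with
$$\partial_xP_ue=\eta(u),\qquad\partial_tP_ue=-q(u),\qquad P_ue(0,x)=\int_0^x\eta(u_0).$$
This defines a Lipschitz map $(t,x)\mapsto P_u(t,x)\in\mathcal E^*$. Note that $P_ue_t=t$ and $P_ue_x=x$. Put $\Phi_u^{i,k}=P_uN_i^k$.

**Lemma 5.** Let $\Phi=\Phi_u^{i,k}$.

(a) For $0\le s<t$ and $x\in\mathbb R$, there is $y\in x-(t-s)I_i$ with $\Phi(s,y)=\Phi(t,x)$.

(b) For each $t$ there is a nondecreasing map $x\mapsto y(x)\in x-tI_i$ with $\Phi(t,x)=\Phi(0,y(x))$.

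*Proof.* (a) For smooth $\chi\ge0$, the pair $\int\chi(k)\operatorname{sgn}(w_i-k)N_i^k\,dk$ is a smooth entropy pair, because $N_i^k$ vanishes on $\{w_i=k\}$. It is admissible, because each $|\rho_i^k|$ is convex along the straight fields. Let $\chi$ tend to a Dirac mass. With $\sigma=\sigma_i^k(u)\in I_i$ we obtain
$$\Phi_t+\sigma\Phi_x=0,\qquad |\Phi_x|_t+(\sigma|\Phi_x|)_x\le0 .$$
For smooth $g\ge0$, multiply the test function in the inequality by the Lipschitz function $g(\Phi)$. By the first identity, this gives
$$\big(g(\Phi)|\Phi_x|\big)_t+\big(\sigma g(\Phi)|\Phi_x|\big)_x\le0 .\tag{7}$$

Suppose (a) fails, and let $z=\Phi(t,x)$. Let $J_\tau$ be the $\varepsilon$-neighbourhood of $x-(t-\tau)I_i$. For small $\varepsilon$ we can choose $g\geq 0$ with $g(z)>0$ and with $g(\Phi(\tau,\cdot))=0$ on $J_\tau$ for $s\le\tau\le s+\varepsilon$.

Since $\sigma\in I_i$, (7) shows that $\int_{J_\tau}g(\Phi)|\Phi_x|\,dx$ is essentially nonincreasing on $(s,t)$. Hence it vanishes. If $G'=g$, then $G(\Phi)$ has zero gradient on this trapezoid and is constant there. But $G$ takes the value $G(z)$ only at $z$, a contradiction.

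(b) Iterate (a) on finer and finer partitions of $[0,t]$ and use Arzelà–Ascoli. This gives a Lipschitz curve from time $0$ to $(t,x)$, with speed in $I_i$, on which $\Phi$ is constant. Let $y(x)$ be the least starting point of such a curve. If $x<x'$ and $y(x)>y(x')$, the two curves meet. Switching curves at the meeting point contradicts the minimality of $y(x)$. ∎

Call $t$ *good* for $u$ if $\partial_x\Phi_u^{i,k}(t,\cdot)=\rho_i^k(u(t,\cdot))$ for all $i,k$. Almost every $t$ is good, and so is $t=0$, with $u(0)=u_0$.

**Lemma 6.** Let $t,t'\le T$ be good for the entropy solutions $u,v$ respectively. Let $J$ be a bounded interval and $J'$ its closed $T\max_{i,W}|\lambda_i|$-neighbourhood. Let $\bar u:J'\to E$ be a step function. Put
$$d=\|u_0-\bar u\|_{L^1(J')}+\|v_0-\bar u\|_{L^1(J')},\qquad Z=\sup_{i,\,k,\,x\in J}|\Phi_u^{i,k}(t,x)-\Phi_v^{i,k}(t',x)| .$$
Then
$$\int_J|u(t)-v(t')|^2dx\le C\big(d+(1+\mathrm{TV}\,\bar u)Z\big).$$

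*Proof.* Fix $i$ and $k$. Split $J'$ into $n(k)$ intervals on each of which $\rho_i^k(\bar u)$ does not change sign. By the coarea formula we can arrange $\int_{W_i}n(k)\,dk\le C(1+\mathrm{TV}\,\bar u)$.

The variation of $\Phi_u^{i,k}(0,\cdot)$ in the direction opposite to these signs, summed over the intervals, is at most $Cd$. Composition with a nondecreasing map increases neither positive nor negative variation.

Write $\rho_u=\rho_i^k(u(t))$ and $\rho_v=\rho_i^k(v(t'))$. By Lemma 5(b), there are functions $\varsigma_u,\varsigma_v:J\to\{\pm1\}$, each with at most $n(k)$ intervals of constancy, such that
$$\int_JR\le Cd,\qquad R:=(\varsigma_u\rho_u)^-+(\varsigma_v\rho_v)^- .$$
Where $\varsigma_u=\varsigma_v$ and $\rho_u\rho_v<0$, we have $\min(|\rho_u|,|\rho_v|)\le R$. The set where $\varsigma_u=-\varsigma_v$ consists of at most $2n(k)$ intervals on which both signs are constant. On each of them,
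$$\int(|\rho_u|+|\rho_v|)=\varsigma_u\int(\rho_u-\rho_v)+2\int R\le2Z+2\int R .$$
Therefore
$$\int_{J\cap\{\rho_u\rho_v<0\}}\min(|\rho_u|,|\rho_v|)\,dx\le C(d+n(k)Z).$$
Integrate in $k$. By Lemma 1, the left side becomes at least $c\int_J|w_i(u(t))-w_i(v(t'))|^2$. Summing over $i$ finishes the proof. ∎

### Proof of Theorem A

*Continuity.* Apply Lemma 6 with $v=u$. Here $Z\le C|t-t'|$, and $d$ can be made arbitrarily small by the choice of $\bar u$. So $u$ is uniformly continuous into $L^2(J)$ on the good times in $[0,T]$. We use its continuous representative, for which every time is good.

*Compactness.* The functions $\Phi_{u^m}^{i,k}(t,x)$ are locally equi-Lipschitz in $(k,t,x)$, so a subsequence converges locally uniformly. By Lemma 6, with $\bar u$ close to $u_0$, this subsequence is Cauchy in $C([0,T];L^2(J))$. The definition of entropy solution passes to the limit.

*Existence.* By compactness it suffices to treat step data with values on a dyadic grid of $E$. We use polygonal front tracking, as in [2, 3, 9].

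Divide each side of $E$ into $2^m$ equal parts. Solve a Riemann problem between grid states by changing $w_1,\dots,w_n$ in turn. For $i\in\mathsf L$, use one contact discontinuity. For $i\in\mathsf S$, the system restricts on the $i$-line to a scalar law $s_t+\varphi(s)_x=0$. Use the entropy solution for the piecewise linear interpolant of $\varphi$ at the grid points.

The $i$-fronts have speeds in $I_i$. Contact discontinuities conserve all entropies, since $q-\lambda_i\eta$ is constant along their curves. On a straight line, an admissible pair restricts to a convex scalar entropy pair. The slope of the interpolant differs from $\varphi'$ by $O(2^{-m})$, so the entropy production of a front is at most $O(2^{-m})$ times its size. It is zero for pairs in $\mathcal E$.

Regard each front as a bundle of unit grid jumps. Consider three integers: the number of unit jumps; the number of pairs of unit jumps whose left member belongs to a higher family than the right one; and the number of fronts.

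The first never increases at an interaction. If it is unchanged and different families meet, the second decreases. Otherwise, admissible fronts of one family and one sign merge into a single front, and the third decreases. So the triple decreases lexicographically, and there are only finitely many interactions.

The total variation of each $w_i$ does not increase. Helly's theorem gives a BV entropy solution as $m\to\infty$. ∎

## 4. Proof of Theorem B

After replacing some $w_i$ by $-w_i$, we may assume that $\partial_i\lambda_i\ge0$ on $E$ for every monotone field.

**Lemma 7.** Let $I$ be a compact interval, and let $\Psi(k,\tau,\xi)$ be defined on $[a,b]\times[0,t]\times\mathbb R^m$. Suppose that $\Psi$ and $\partial_k\Psi$ are continuous, and Lipschitz in $(\tau,\xi)$ uniformly in $k$. Suppose also that for all $k$, $\xi$ and $\tau'<\tau$ there is $\xi'\in\xi-(\tau-\tau')I^m$ with $\Psi(k,\tau',\xi')=\Psi(k,\tau,\xi)$.

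Fix $\xi_0$ and set
$$Q_\tau=\xi_0-(t-\tau)I^m,\qquad H(\tau)=\max_{\xi\in Q_\tau}\min_k\Psi(k,\tau,\xi).$$
Let $O$ be an open interval. Assume that the minimizing $k$ is unique whenever $0<\tau<t$, $\xi\in Q_\tau$, and the minimum lies in $O$. Then no $z\in O$ satisfies $H(0)<z<H(t)$.

*Proof.* The function $H$ is Lipschitz. Suppose $0<\tau<t$ and $H(\tau)\in O$. Let $p=(\tau,\xi)$ realize the maximum, with unique minimizer $k_*$.

For small $\varepsilon>0$ choose $p'=(\tau-\varepsilon,\xi')$ as in the hypothesis, with $\Psi(k_*,p')=\Psi(k_*,p)$. Then $\xi'\in Q_{\tau-\varepsilon}$. Let $k'$ be a minimizer at $p'$. By uniqueness, $k'\to k_*$ as $\varepsilon\to0$. Hence
$$H(\tau-\varepsilon)\ge\Psi(k',p')\ge\Psi(k',p)-C_\Psi|k'-k_*|\varepsilon\ge H(\tau)-o(\varepsilon).$$
So $H'\le0$ almost everywhere on $\{H\in O\}$, and the claim follows. ∎

**Proposition 8 (Hopf–Lax formula).** Let $i\in\mathsf S$ be monotone on $E$, let $u$ be an entropy solution, and write $\Phi^k=\Phi_u^{i,k}$. For all $t>0$ and $x\in\mathbb R$,
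$$\max_{y\in\mathbb R}\ \min_{k\in[a_i,b_i]}\big(\Phi^k(t,x)-\Phi^k(0,y)\big)=0 .$$

*Proof.* For a constant $\lambda$ we have, almost everywhere,
$$(\partial_t+\lambda\partial_x)\Phi_u^{j,k}=(\lambda-\sigma_j^k)\rho_j^k,\qquad(\partial_t+\lambda\partial_x)P_uM_j[g]=(\lambda-\lambda_j)m_jg(w_j).\tag{8}$$
A Lipschitz function whose derivative in a fixed direction has one sign almost everywhere is monotone on every line in that direction. Hence
$$P_u(\tau,\xi)-P_u(\tau',\xi')\in\mathcal B_i\quad\text{if }\tau>\tau'\text{ and }\xi-\xi'\in(\tau-\tau')I_i .\tag{9}$$
Below, Lemma 5(a) supplies the hypothesis on level sets in Lemma 7, with $I=I_i$.

*Some $y$ gives a nonnegative minimum.* Apply Lemma 7 with $\xi_0=x$, $O=(-\infty,0)$, and
$$\Psi(k,\tau,\xi)=\exp(-Kk)\big(\Phi^k(t,x)-\Phi^k(\tau,\xi)\big).$$
If the minimum is $-\theta<0$, the minimizer is unique by (9) and Lemma 4(a). Since $H(t)=0$, we obtain $H(0)\ge0$.

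*Every $y$ gives a nonpositive minimum.* Fix $y$. By Lemma 4(b), there is $\varepsilon>0$ such that $\psi(k):=-\zeta_*(N(k))-\varepsilon\exp(Kk)$ is positive on $[a_i,b_i]$. Take $\xi_0=x$, $O=(0,\infty)$, and
$$\Psi(k,\tau,\xi)=\big(\Phi^k(\tau,\xi)-\Phi^k(0,y)\big)/\psi(k).$$
At time $0$, $\Phi^{a_i}$ is nondecreasing and $\Phi^{b_i}$ is nonincreasing. Thus $H(0)\le0$.

Suppose $\tau>0$ and $\min_k\Psi=\theta>0$. Then $\lambda=(\xi-y)/\tau$ lies in $I_i$. Indeed, by (8), $\lambda>\max I_i$ would give $\Psi(b_i,\tau,\xi)\le0$, and $\lambda<\min I_i$ would give $\Psi(a_i,\tau,\xi)\le0$.

So $\zeta=P_u(\tau,\xi)-P_u(0,y)+\theta\zeta_*$ belongs to $\mathcal B_i$, and
$$\psi(k)(\Psi-\theta)=\zeta(N(k))+\theta\varepsilon\exp(Kk).$$
By Lemma 4(a), the minimizer is unique. Lemma 7 gives $H(t)\le0$. ∎

**Proposition 9.** If $\delta=\delta(E)$ is sufficiently small, then any two entropy solutions satisfy
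$$\sup_{t,x}\|P_u(t,x)-P_v(t,x)\|\le C\varepsilon_0,\qquad\varepsilon_0:=\sup_y\|P_u(0,y)-P_v(0,y)\| .$$

*Proof.* Assume $\varepsilon_0<\infty$ and fix $T$. Set
$$Z=\sup_{[0,T]\times\mathbb R}\|P_u-P_v\|\le\varepsilon_0+CT<\infty .$$
We first show that, for $i\in\mathsf S$, $0<t\le T$ and $x\in\mathbb R$,
$$\min_{k\in[a_i,b_i]}(\Phi_u^{i,k}-\Phi_v^{i,k})(t,x)\le C(\varepsilon_0+\delta^2Z).\tag{10}$$
We drop the index $i$ from $\Phi$.

*Step 1: monotone straight fields.* By Proposition 8 for $v$, there is $y$ with $\Phi_v^k(t,x)\ge\Phi_v^k(0,y)$ for all $k\in[a_i,b_i]$. By Proposition 8 for $u$, some such $k$ satisfies $\Phi_u^k(t,x)\le\Phi_u^k(0,y)$. Subtracting gives (10).

*Step 2: the other straight fields.* Here $b_i-a_i\le\delta$. For small $\delta$, Lemma 1 gives $\partial_k\rho_i^k\le-c$ on $E$ for $k\in[a_i,b_i]$. For $\tau\le t$ write
$$F(k):=\Phi_u^k(\tau,\xi_1)-\Phi_v^k(\tau,\xi_2)=(\Phi_u^k-\Phi_v^k)(\tau,\xi_1)+\int_{\xi_2}^{\xi_1}\rho_i^k(v(\tau,z))\,dz .$$
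The first term on the right has $C^2$ norm in $k$ at most $CZ$. The integral has first derivative at least $c|\xi_1-\xi_2|$ in modulus, and second derivative at most $C|\xi_1-\xi_2|$ in modulus. Hence
$$|F''|\le C_1(|F'|+Z).$$

Assume $2C_1\delta\le1$. Take any $A>C_1Z$ and put $\Psi=F+A(k-a_i)^2$. At a critical point in $k$ we have $|F'|\le2A\delta$, so
$$\partial_k^2\Psi\ge2A-2C_1A\delta-C_1Z>0 .$$
Thus $\Psi$ has no interior local maximum in $k$, and its minimizer is always unique. Lemma 7, with $m=2$, $\xi_0=(x,x)$ and $O=\mathbb R$, gives $H(t)\le H(0)$.

At $\tau=0$, the integral in $F$ has weakly opposite signs at $k=a_i$ and $k=b_i$, so it vanishes for some $k$. Therefore $H(0)\le C\varepsilon_0+A\delta^2$. Letting $A\downarrow C_1Z$ proves (10).

*Step 3: curved contact fields.* Let $j\in\mathsf L$ and $Y_u=P_uM_j[1]$. Since $\partial_xY_u\ge c$, the map $(t,x)\mapsto(t,Y_u)$ is a bi-Lipschitz change of variables. We have $\nabla P_uM_j[g]=g(w_j)\nabla Y_u$, and therefore
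$$P_uM_j[g]=G_u(Y_u),\qquad\text{where }\ G_u'(Y_u(0,y))=g(w_j(u_0(y))).\tag{11}$$
The same holds for $v$. Comparing the two identities at $t=0$ gives $\sup|G_u-G_v|\le C\varepsilon_0\|g\|_{C^1}$.

At a given point $(t,x)$, (11) also gives
$$G_u(Y_u)-G_u(Y_v)=(Y_u-Y_v)\int g\,d\nu_j .$$
Here $\nu_j$ is the distribution of $w_j(u_0)\circ Y_u(0,\cdot)^{-1}$ on the interval between $Y_v$ and $Y_u$, and is arbitrary if $Y_u=Y_v$. It does not depend on $g$. So $\zeta=P_u(t,x)-P_v(t,x)$ is $(\nu,C\varepsilon_0)$-balanced.

*Step 4: conclusion.* Combine (10), the same estimate with $u$ and $v$ exchanged, and the intermediate value theorem. For each $i\in\mathsf S$ we obtain $k_i$ with $|\zeta(N_i^{k_i})|\le C(\varepsilon_0+\delta^2Z)$. Also $\zeta(e_t)=\zeta(e_x)=0$.

Lemma 3 now gives $Z\le C(\varepsilon_0+\delta^2Z)$, with $C$ independent of $E$ and $T$. For small $\delta$, the last term can be absorbed. ∎

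**Proof of Theorem B.** If $u_0=v_0$, then $\varepsilon_0=0$, so $P_u=P_v$ and $u=v$. Together with Theorem A, uniqueness gives the semigroup property and properties 1 and 2.

The Riemann solution changes $w_1,\dots,w_n$ in turn, each by a contact discontinuity or by the scalar entropy solution on a line. Juxtaposed Riemann solutions therefore form an entropy solution for a short time. Continue it by Theorem A. Uniqueness then gives property 3.

We always have $\varepsilon_0\le C\|u_0-v_0\|_{L^1}$. For Temple systems, $\dim\mathcal E=n+2$ by Lemma 2, so $\mathcal E$ is spanned by $e_t$, $e_x$ and the components of $(u,f)$. In that case $\varepsilon_0\le C\|u_0-v_0\|_*$. Applying Proposition 9 to the components of $(u,f)$ gives (c) and the first estimate in (b).

For the second estimate in (b), use Lemma 6 with $t'=t$ and $Z\le C\|u_0-v_0\|_{L^1}$. Let $\bar u\to v_0$ in $L^1(J')$ with $\mathrm{TV}\,\bar u\le\mathrm{TV}\,v_0$, and then let $J\uparrow\mathbb R$. ∎

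## 5. Proof of Theorem C

In the example, a stationary jump is crossed by infinitely many triples of contact discontinuities, accumulating at $t=0$. A sharp jump stays sharp. A slightly spread jump is spread further, at a geometric rate, by the successive crossings.

### The system

Let $W=E=[-1,1]^3\times[-\frac12,\frac12]$. For a large integer $N\geq 8$ put
$$d=\frac1{4N},\qquad\gamma=16d^2,\qquad h(k)=\gamma\sin^2\frac{\pi k}{2d}.$$
Then $\|h\|_{C^1}=O(d)$. At the points $k_l=ld$, $|l|\le2N$, the function $h$ equals $0$ for even $l$ and $\gamma$ for odd $l$. In particular $h(0)=h(\pm\frac12)=0$.

With $h=h(w_4)$, $\alpha=w_2-\frac12(w_1+w_3)$ and $\beta=2w_2-\frac12(w_1+3w_3)$, define
$$u_4=\frac{w_4-h\beta}{1+hw_2},\qquad u_1=w_1,\qquad u_2=(2+u_4)w_2,\qquad u_3=3w_3,$$
$$f_4=\frac{h\alpha}{1+hw_2},\qquad f_1=-w_1,\qquad f_2=-(1-f_4)w_2,\qquad f_3=-w_3 .$$
For large $N$, the map $w\mapsto u$ is $C^1$-close to the embedding $(w_1,(2+w_4)w_2,3w_3,w_4)$. It is therefore an embedding, and $f$ is a smooth function of $u$.

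On the level set $\{w_j=k\}$, for $j=1,2,3,4$ respectively, we have
$$\begin{aligned}
u_1&=k,& f_1&=-k;\\
u_2-ku_4&=2k,& f_2-kf_4&=-k;\\
u_3&=3k,& f_3&=-k;\\
u_4+h(k)\big(u_2-\tfrac{u_1+u_3}2\big)&=k,\quad& f_4+h(k)\big(f_2-\tfrac{f_1+f_3}2\big)&=0 .
\end{aligned}\tag{12}$$
Thus $\partial_iu$ and $\partial_if$ are annihilated by the same three independent covectors, and these covectors are constant along the $i$-curve. So $\partial_if=\lambda_i\partial_iu$ and every field is straight.

As $N\to\infty$, the speeds converge uniformly to $-1$, $-1/(2+w_4)\in[-\frac23,-\frac25]$, $-\frac13$ and $0$. Hence (A1) holds for large $N$, which we now fix.

We have $\lambda_1=-1$ and $\lambda_3=-\frac13$. Also $f_2$ is the product of $u_2$ and
$$-\frac{1-f_4}{2+u_4}=-\frac{1+h(w_1+w_3)/2}{2+w_4+h(w_1+3w_3)/2}.$$
This factor is independent of $w_2$, so it equals $\lambda_2$. The first three fields are therefore linearly degenerate. The $\rho_i^k$ are affine in $u$, and the entropy $\sum_i\int_{W_i}|\rho_i^k|\,dk$ has a positive definite Hessian.

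### The first solution

Let $g=1+\gamma/2$ and $\tau_m=g^{-m}$. Let $t_m$ be the midpoint of $(\tau_{m+1},\tau_m)$, and let $\ell_m=\ell_0g^{-m}$ be its half-length. Let $b_M=(-1)^m$ on this interval for $0\le m\le M$, and $b_M=0$ elsewhere. Define $u^M$ by
$$w_1=b_M(t+x),\quad w_2=b_M\big(t+2x+\tfrac{|x|}2\big),\quad w_3=b_M(t+3x),\quad w_4=\tfrac12\operatorname{sgn}x .$$

For $x\neq0$, all jumps are contact discontinuities of the first three fields. At $x=0$ we have $w_1=w_2=w_3$, and $f$ is constant along the corresponding $4$-line. So $\lambda_4=0$ on that line, and the stationary jump conserves every entropy.

Thus $u^M$ is an entropy solution with finitely many fronts. As $M\to\infty$, it converges to an entropy solution $u$, whose datum we call $u_0$. The potential of $(u_4,f_4)$ for this solution is $|x|/2$.

### The second solution

Set
$$\kappa=\frac{d\ell_0}{6g},\qquad\varepsilon=\varepsilon_M=2\kappa g^{-M},\qquad\text{so that }\ 6\varepsilon\le\tau_{M+1}.$$
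Modify $u^M(0)$ by setting $w_4=0$ on $|x|<2\varepsilon$. These data also converge to $u_0$ in $L^1_{\rm loc}$.

Let $v^M$ be *any* entropy solution with the modified datum. Let $U_1,U_2,U_3,V$ be the potentials of its four components, normalized by $U_j(0,0)=0$ and $V(0,0)=\varepsilon$. Then $V(0,x)=\max(|x|/2,\varepsilon)$. We claim that
$$V(t_0,0)\ge\kappa\qquad\text{for every }M.\tag{13}$$

Put $Y_1=t+x$, $Y_2=t+2x+V$, $Y_3=t+3x$, and $B(\tau)=\int_0^\tau b_M$. Then $\nabla U_j=w_j\nabla Y_j$ and $\partial_xY_j\ge1$. Also $U_j=B(Y_j)$ at $t=0$, because $6\varepsilon\le\tau_{M+1}$. As in (11), it follows that $U_j=B(Y_j)$ for all $t$.

By the last line of (12), the potential of $N_4^k$ is, up to a positive factor and an additive constant,
$$\Phi^k=V-kx+h(k)\Theta,\qquad\Theta=B(t+2x+V)-\tfrac12B(t+x)-\tfrac12B(t+3x).$$
By Lemma 5(a), $c_l(t):=\inf_x\Phi^{k_l}(t,x)$ is nondecreasing in $t$.

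At $t=0$, we have $\Phi^k=\varepsilon-kx$ on $|x|\le2\varepsilon$, and $x\,\partial_x\Phi^k\ge0$ outside this interval. Hence
$$c_l(0)=\varepsilon(1-2|k_l|)\ge\tfrac\varepsilon2\psi(k_l),\qquad\psi(k):=1-4k^2 .$$
Taking $l=\pm2N$ gives $V\ge|x|/2$ at all times. Since $B$ is $1$-Lipschitz, this implies $|\Theta|\le2V$.

Define the nondecreasing function
$$\theta(t)=\min_{|l|<2N}\frac{c_l(t)}{\psi(k_l)}\ \ge\ \frac\varepsilon2 .$$
Let $0\le m\le M$ and $|l|<2N$, with $l+m$ odd. We estimate $\Phi^{k_l}(t_m,x)$ in two cases.

*Case $V>\ell_m/6$.* Since $\gamma\le d/2$,
$$\Phi^{k_l}\ge V(1-2|k_l|-2\gamma)\ge dV\ge d\ell_m/6 .$$

*Case $V\le\ell_m/6$.* All three arguments of $B$ lie in $[\tau_{m+1},\tau_m]$. So $\Theta=(-1)^mV$, and
$$\Phi^k=\big(1+(-1)^mh(k)\big)V-kx .$$
The coefficients of $V$ at $k_{l-1}$ and $k_{l+1}$ are equal. The coefficient at $k_l$ is $R$ times as large, where $R=1+\gamma$ or $R=1/(1-\gamma)$. In both cases $1+\gamma\le R\le1+2\gamma$.

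The numbers $p_\pm=\frac12\big(R\mp(R-1)k_l/d\big)$ are nonnegative. They satisfy $p_++p_-=R$ and $p_+k_{l+1}+p_-k_{l-1}=k_l$. Hence, at this point,
$$\Phi^{k_l}=p_+\Phi^{k_{l+1}}+p_-\Phi^{k_{l-1}} .$$
A direct computation gives
$$p_+\psi(k_{l+1})+p_-\psi(k_{l-1})=\psi(k_l)+(R-1)(1+4k_l^2)-4Rd^2\ge\psi(k_l)+\frac\gamma2\ge g\,\psi(k_l).$$
Since $c_{\pm2N}\ge0=\psi(k_{\pm 2N})$, we obtain $\Phi^{k_l}\ge g\,\theta(t_m)\psi(k_l)$.

The two cases together give
$$c_l(t_m)\ge\min\{g\theta(t_m),\,d\ell_m/6\}\,\psi(k_l)\qquad\text{for }l+m\text{ odd}.$$
The other parity of $l$ is covered at the later time $t_{m-1}$. By monotonicity in time,
$$\theta(t_{m-1})\ge\min\{g\theta(t_m),\ \kappa g^{-(m-1)}\}\qquad(1\le m\le M).$$
Starting from $\theta(t_M)\ge\kappa g^{-M}$, induction gives $\theta(t_0)\ge\kappa$. Since $\Phi^0=V$ and $\psi(0)=1$, this proves (13).

Choose for $v^M$ the BV solutions constructed in Section 3. By Theorem A, a subsequence converges to an entropy solution $v$ with datum $u_0$. The potentials converge locally uniformly, and $\varepsilon_M\to0$. So the fourth potential of $v$ vanishes at $(0,0)$ and is at least $\kappa$ at $(t_0,0)$. The fourth potential of $u$ vanishes at both points. Hence $v\ne u$.

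Finally, suppose that a semigroup has properties 1–3. Its trajectory from $u^M(0)$ is $u^M$: the set of times of agreement is closed by property 1 and open to the right by property 3. Its trajectory from the modified datum satisfies (13), by property 2. Both sequences of data converge to $u_0$, which contradicts property 1. ∎

The example has four equations. I do not know whether non-uniqueness can occur under (A1) and (A2) with two or three equations.

## References

1. L. Ambrosio, G. Crippa, A. Figalli, L. V. Spinolo, *Some new well-posedness results for continuity and transport equations, and applications to the chromatography system*, arXiv:0904.0359.
2. P. Baiti, A. Bressan, *The semigroup generated by a Temple class system with large data*, Differential Integral Equations 10 (1997), 401–418.
3. S. Bianchini, *The semigroup generated by a Temple class system with non-convex flux function*, Differential Integral Equations 13 (2000), 1529–1550.
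4. S. Bianchini, *Stability of $L^\infty$ solutions for hyperbolic systems with coinciding shocks and rarefactions*, SIAM J. Math. Anal. 33 (2001); arXiv:math/0006094.
5. A. Bressan, P. Goatin, *Stability of $L^\infty$ solutions of Temple class systems*, Differential Integral Equations 13 (2000), 1503–1528.
6. A. Bressan, E. Marconi, G. Vaidya, *Uniqueness domains for $L^\infty$ solutions of $2\times2$ hyperbolic conservation laws*, arXiv:2505.00420.
7. A. Bressan, W. Shen, *Uniqueness for discontinuous ODE and conservation laws*, Nonlinear Anal. 34 (1998).
8. J. Cheng, C. Faile, S. G. Krupa, *The unique limit of the Glimm–Lax construction for Sobolev data and obstructions to 1-d convex integration*, arXiv:2601.01349.
9. C. M. Dafermos, *Polygonal approximations of solutions of the initial value problem for a conservation law*, J. Math. Anal. Appl. 38 (1972).
10. B. Haspot, A. Jana, *Oleinik estimate for a class of Temple systems via vanishing viscosity limit*, arXiv:2611.34833.
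11. A. Heibig, *Existence and uniqueness of solutions for some hyperbolic systems of conservation laws*, Arch. Rational Mech. Anal. 126 (1994).
12. S. G. Krupa, *The computational ansatz for convex integration of hyperbolic systems and a resolution of the Strong Trace Conjecture*, arXiv:2609.09353.
13. P.-L. Lions, P. E. Souganidis, *Fully nonlinear stochastic partial differential equations*, C. R. Acad. Sci. Paris Sér. I 326 (1998).
14. Y.-J. Peng, Y.-F. Yang, *Long-time behaviors and stability of entropy solutions for linearly degenerate hyperbolic systems of rich type*, arXiv:1204.3676.
15. D. Serre, *Solutions à variations bornées pour certains systèmes hyperboliques de lois de conservation*, J. Differential Equations 68 (1987).
16. D. Serre, *Systems of Conservation Laws 2*, Cambridge University Press, 2000, Chapters 12–13.
17. E. Marconi, L. V. Spinolo, *Well-posedness results for the Generalized Aw–Rascle–Zhang model*, arXiv:2505.10104.
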